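\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,longtable}
\newcommand\kk{\Bbbk}
\newcommand\g{\mathfrak g}
\newcommand\n{\mathfrak n}
\newcommand\p{\mathfrak p}
\newcommand\s{\mathfrak s}
\newcommand\lf{\mathfrak l}
\newcommand\af{\mathfrak a}
\newcommand\X{\mathfrak X}
\newcommand\KK{\mathcal K}
\newcommand\D{\mathcal D}
\newcommand\V{\mathcal V}
\newcommand\A{\mathbf A}
\newcommand\Sy{\mathcal S}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\N{\mathbb N}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Der{\operatorname{Der}}
\newcommand\Supp{\operatorname{Supp}}
\newcommand\ord{\operatorname{ord}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PGL{\operatorname{PGL}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}[subsection]
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{defi}[Prop]{Definition}
\numberwithin{equation}{section}
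\title{Luna's conjecture in arbitrary complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group in characteristic zero. Its
spherical homogeneous spaces are classified by Luna's combinatorial
data. We remove the assumption of sphericity. To any $G$-variety we
assign a Luna system, made of its $B$-semiinvariant rational functions,
its spherical roots and the valuations of its colors. We list four
axioms and prove that every system satisfying them comes from a
$G$-variety, unique up to equivariant birational equivalence. In
particular, the conjugacy classes of all algebraic subgroups of $G$ are
described by Luna systems.
\end{abstract}
\maketitle

\section{Introduction}
We begin with the objects to be classified.

The ground field $\kk$ is algebraically closed of characteristic zero,
$G$ is a connected reductive group, $T\subset B$ are a maximal torus and
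a Borel subgroup, and $\Pi$ is the set of simple roots. All
$G$-varieties are irreducible and normal. The {\it complexity} of a
$G$-variety $X$ is the transcendence degree of $\kk(X)^B$, and $X$ is
{\it spherical} if it is zero. A {\it color} is a $B$-stable prime
divisor that is not $G$-stable. A simple root $\alpha$ {\it moves} a
color if the minimal parabolic subgroup $P_\alpha$ does not preserve it.

Luna and Vust, \cite{LV}, described the $G$-varieties in a given
equivariant birational class by means of $B$-semiinvariant functions,
invariant valuations and colors. Their theory works in any complexity,
but it does not say which birational classes exist. In complexity zero
the answer was conjectured by Luna, \cite{Luna}. Its uniqueness part is
a theorem of Losev, \cite{Losev}, and the existence part was completed
by Bravi and Pezzini, \cite{BP}; see also \cite{CF}. In positive
complexity there are results for varieties with spherical orbits,
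\cite{AB}, \cite{Langlois}, and lists of the affine homogeneous spaces of
complexity one, \cite{Pan}, \cite{AC}. In this paper we formulate and
prove Luna's conjecture for all $G$-varieties. The main point is
existence.

Let us describe the invariants. A {\it graded field} is an algebra
$\KK=\bigoplus_{\lambda\in\X}\KK_\lambda$ isomorphic to the group algebra
$K[\X]$, where $\X$ is a sublattice of $\X(T)$ and $K=\KK_0$ is a
finitely generated field over $\kk$. The basic example is
$\KK_X:=\bigoplus_\lambda\kk(X)^{(B)}_\lambda$. A {\it valuation} of
$\KK$ is a homomorphism $v$ from the group of nonzero homogeneous
elements to $\Z$ whose restriction to $K$ is a trivial or divisorial
valuation over $\kk$. It is {\it central} if $v|_K=0$. Central valuations
are the same as elements of $\Hom(\X,\Z)$.

\begin{Def}\label{def:pencil}
Let $\alpha\in\Pi\cap\X$. An {\it $\alpha$-pencil} is a set
$\D(\alpha)$ of valuations of $\KK$ together with a {\it coefficient}
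$\theta_\alpha$, of one of the following two types.

(T) $\D(\alpha)=\{v^+,v^-\}$, where $v^+\ne v^-$ are central,
$v^\pm(\alpha)=1$ and $v^++v^-=\alpha^\vee|_\X$. The coefficient is a
nonzero element of $\KK_{-\alpha}$. We put $K_\alpha:=K$.

(F) $K$ is the function field of a smooth conic over a subfield
$K_\alpha\supset\kk$, the coefficient is a nonzero $K_\alpha$-derivation
$K\to\KK_{-\alpha}$, and $\D(\alpha)$ has one element $v_c$ for each
closed point $c$ of the conic. We require that
\begin{enumerate}
\item $v_c|_K=e_c\ord_c$ with $e_c\geqslant1$, and
$v_c(\theta_\alpha t_c)=e_c-1$ for a uniformizer $t_c$;
\item the numbers $e_c>1$, each repeated $\deg c$ times, are the
branching orders of a finite subgroup $\Gamma\subset\PGL_2$, that is,
they form one of the lists $\varnothing$, $(n,n)$, $(2,2,n)$, $(2,3,3)$,
$(2,3,4)$, $(2,3,5)$;
\item for any nonzero $a\in\KK_\lambda$ almost all $v_c(a)$ vanish and
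$$\sum_c\frac{\#\Gamma\cdot\deg c}{e_c}\,v_c(a)=\langle\alpha^\vee,\lambda\rangle.$$
\end{enumerate}
In type (F) we set $v(\theta_\alpha):=\inf_{a\in K^\times}v(\theta_\alpha(a)/a)$
for any valuation $v$.
\end{Def}

In both types $v(\theta_\alpha)=-1$ for $v\in\D(\alpha)$.

\begin{Def}\label{def:system}
A {\it Luna system} consists of a graded field $\KK$, subsets
$\Pi^p\subset\Pi$ and $\Sigma\subset\X$, a nonzero element
$\theta_\sigma\in\KK_{-\sigma}$ for each $\sigma\in\Sigma\setminus\Pi$,
and a pencil $(\D(\alpha),\theta_\alpha)$ for each
$\alpha\in\Sigma\cap\Pi$. With $\A:=\bigcup_\alpha\D(\alpha)$, the axioms
are as follows.
\begin{itemize}
\item[(S)] $\Pi^p$ is orthogonal to $\X$, and every $\sigma\in\Sigma$ is
one of the spherical roots compatible with $\Pi^p$ (they are listed in
Section \ref{S:notation}).
\item[($\Sigma$1)] If $\alpha\in\Pi$ and $2\alpha\in\Sigma$, then
$\alpha^\vee$ is even on $\X$ and nonpositive on
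$\Sigma\setminus\{2\alpha\}$.
\item[($\Sigma$2)] If $\alpha,\beta\in\Pi$ are orthogonal and
$\alpha+\beta\in\Sigma$, then $\alpha^\vee=\beta^\vee$ on $\X$.
\item[(A)] If $v\in\A$ and $\sigma\in\Sigma$, then
$v(\theta_\sigma)\geqslant0$ unless $\sigma\in\Pi$ and $v\in\D(\sigma)$.
\end{itemize}
Two systems with the same $\Pi^p,\Sigma$ are {\it isomorphic} if an
isomorphism of graded $\kk$-algebras matches their sets $\D(\alpha)$ and,
up to factors in $\kk^\times$, their coefficients.
\end{Def}

To a $G$-variety $X$ we shall assign a Luna system $\Sy_X$. Its graded
field is $\KK_X$, and $\Pi^p$ consists of the simple roots moving no
color. A simple root $\alpha$ lies in $\Sigma$ iff the colors moved by
$\alpha$ define more than one valuation of $\KK_X$, and these valuations
form $\D(\alpha)$. The set $\Sigma$ and the coefficients are the leading
terms of $X$ viewed as a deformation of its horospherical contraction,
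see Subsections \ref{SS:ample}, \ref{SS:end}.

\begin{Thm}\label{Thm:1}
The map $X\mapsto\Sy_X$ is a bijection from the set of equivariant
birational classes of $G$-varieties onto the set of isomorphism classes
of Luna systems. A valuation $v$ of $\KK_X$ comes from a $G$-invariant
valuation of $\kk(X)$ iff $v(\theta_\sigma)\geqslant0$ for all
$\sigma\in\Sigma$.
\end{Thm}

Thus the theorem says exactly which data can serve as the input of the
Luna--Vust theory. For $K=\kk$ it is Luna's conjecture, written in terms
of the spherical roots of the normalizer, as in \cite{Losev}, Theorem 2.
In positive complexity the data are no longer discrete, and cannot be,
since $G$-torsors over $K$-subfields are among the objects classified.
What survives is that all compatibilities between different spherical
roots are conditions on lattices and valuations.

\begin{Thm}\label{Thm:2}
The map $H\mapsto\Sy_{G/H}$ is a bijection from the set of conjugacy
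classes of algebraic subgroups of $G$ onto the set of isomorphism classes
of Luna systems with $K\cap\bigcap_{\alpha\in\Sigma\cap\Pi}K_\alpha=\kk$.
\end{Thm}

Here is a sample application of the existence part. It is a birational
analogue of the characterization of flag varieties in \cite{OSWW}.

\begin{Thm}\label{Thm:3}
Let $Y$ be a smooth irreducible variety. For each $\alpha\in\Pi$ let a
smooth proper morphism $Y_\alpha\to Z_\alpha$ with fibers $\mathbb P^1$
be given on a dense open subset $Y_\alpha\subset Y$, and let
$\mathcal T_\alpha$ be the saturated subsheaf of the tangent sheaf of
$Y$ extending its relative tangent sheaf. Suppose that, for all
$\alpha,\beta$, the sheaf $\mathcal T_\beta$ has degree
$\langle\alpha^\vee,\beta\rangle$ on the fibers of $Y_\alpha\to Z_\alpha$.
Then there is a $G$-variety $X$ with $\kk(X)^B=\kk(Y)$ and
$\kk(X)^{P_\alpha}=\kk(Z_\alpha)$ for all $\alpha$.
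\end{Thm}

The idea of recovering a variety from its horospherical contraction is
due to Alexeev and Brion, \cite{AB}, and was developed for spherical
varieties in \cite{CF}, \cite{BVS}, \cite{ACF}. We use two results on the
spherical case: the tangent space computed in \cite{ACF}, and the
existence theorem of \cite{BP}, the latter only for at most three
spherical roots. Our normal form is a version of Knop's local structure
theorem, \cite{Knop2}, and the last assertion of Theorem \ref{Thm:1}
makes explicit the valuation cones of \cite{Knop1}. Pencils of type (F)
are modelled on the colors of $\SL_2/\Gamma$, see \cite{Tim}, Section 16.
The obstructions to deformation are handled as follows. Axiom (A) forces
them to be regular along each pencil, and in most cases they have
negative degree along one of the pencils.

Section \ref{S:notation} collects the notation. Section \ref{S:prelim}
sets up the deformation problem, and Section \ref{S:proofs} contains the
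proofs of the three theorems. Each of the last two sections starts with
its own outline.

\section{Notation, terminology and conventions}\label{S:notation}
Lie algebras are denoted by small German letters, and $e_\mu$ is a root
vector of weight $\mu$. Derivations are $\kk$-linear. Elements and
derivations of a graded field are assumed to be homogeneous.

Once $\Pi^p$ is fixed, $P=LN\supset B$ is the parabolic subgroup whose
Levi subgroup $L\supset T$ has simple roots $\Pi^p$, $N$ is its unipotent
radical, and $\n^-$ is opposite to $\n$. A weight $\lambda\in\X$ is
{\it generic} if $\langle\mu^\vee,\lambda\rangle\ne0$ for all roots $\mu$
of $\n$. The {\it nodes} of $\gamma\in\N\Pi$ are the elements of
$\Supp\gamma\setminus\Pi^p$.

A weight $\sigma$ orthogonal to $\Pi^p$ is a {\it spherical root
compatible with $\Pi^p$} if it occurs, with its set of nodes, in the
following table (cf. \cite{BVS}, Section 2). The numbering is
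Bourbaki's, and in $D_3=A_3$ the middle root is $\alpha_1$.

\begin{longtable}{rlll}
&support&$\sigma$&nodes\\\hline
1&$A_1$&$\alpha_1$&$\alpha_1$\\
2&$A_1$&$2\alpha_1$&$\alpha_1$\\
3&$A_1\times A_1$&$\alpha_1+\alpha_1'$&$\alpha_1,\alpha_1'$\\
4&$A_n$, $n\geqslant2$&$\alpha_1+\dots+\alpha_n$&$\alpha_1,\alpha_n$\\
5&$B_n$, $n\geqslant2$&$\alpha_1+\dots+\alpha_n$&$\alpha_1,\alpha_n$\\
6&$B_n$, $n\geqslant2$&$2\alpha_1+\dots+2\alpha_n$&$\alpha_1$\\
7&$B_3$&$\alpha_1+2\alpha_2+3\alpha_3$&$\alpha_3$\\
8&$C_n$, $n\geqslant3$&$\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$&$\alpha_2$, possibly $\alpha_1$\\
9&$D_n$, $n\geqslant3$&$2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$&$\alpha_1$\\
10&$F_4$&$\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$&$\alpha_4$\\
11&$G_2$&$4\alpha_1+2\alpha_2$&$\alpha_1$\\
12&$G_2$&$\alpha_1+\alpha_2$&$\alpha_1,\alpha_2$
\end{longtable}

For a fixed $\Pi^p$ the only proportional pairs are $\alpha,2\alpha$. We
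also use the following symbols.

\begin{longtable}{p{1.7cm}p{10cm}}
$\af$&$=\Hom(\X,\kk)$. An element $h\in\af$, for instance a coroot, is
also viewed as the derivation of $\KK$ equal to $h(\lambda)$ on $\KK_\lambda$.\\
$\af_\gamma$&the span in $\af$ of the $\alpha^\vee$, $\alpha\in\Supp\gamma$.\\
$\deg_\alpha a$&$=\langle\alpha^\vee,\lambda\rangle$ for $a$ of weight $\lambda$.\\
$\Der_{-\gamma}$&the space of derivations of $\KK$ of weight $-\gamma$.\\
$\overline\KK$&the algebraic closure $\overline K[\X\otimes\Q]$ of $\KK$.\\
$\N$&the set of nonnegative integers.\\
$v(\eta)$&$=\inf_a v(\eta(a)/a)$ for a derivation $\eta$.\\
$\V$&the set of valuations with $v(\theta_\sigma)\geqslant0$ for all $\sigma\in\Sigma$.\\
$\rho$&the half-sum of the positive roots.\\
$\Sigma_\gamma$&the set of $\sigma\in\Sigma$ occurring in $\gamma\in\N\Sigma$.
\end{longtable}

\section{Preliminaries}\label{S:prelim}
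In Subsection \ref{SS:charts} we uniformize a pencil by an algebra of
binary forms. Subsection \ref{SS:def} turns $G$-varieties into solutions
of a Maurer--Cartan equation, and Subsection \ref{SS:coh} bounds the
cohomology controlling this equation. Subsection \ref{SS:roots} recalls
the spherical existence theorem and records some combinatorial
properties of $\Sigma$.

\subsection{Charts}\label{SS:charts}
A derivation $\eta$ is {\it logarithmic} at a valuation $v$ if
$v(\eta)\geqslant0$. It is {\it regular} at $v$ if $v(a)\geqslant0$ implies
$v(\eta a)\geqslant0$. Derivations extend uniquely to $\overline\KK$, and
valuations extend with rational values.

\begin{Lem}\label{L:ext}
Let $w$ extend $v$ to $\overline\KK$. Then $w(\eta)=v(\eta)$. If $v$ has
value group $\Z$ and $\eta$ is regular at $v$, then $v(\eta)\geqslant-1$,
and $w(a)\geqslant0$ implies $w(\eta a)>-1$.
\end{Lem}
\begin{proof}
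Extend $v$ to the fraction field of $\KK$ by taking the minimum over
homogeneous components. After completion, any finite extension is
contained in one of the form
$\kappa(\!(\pi)\!)\subset\kappa'(\!(\pi^{1/e})\!)$ with $\kappa'/\kappa$
finite, where both claims are clear.
\end{proof}

Fix an $\alpha$-pencil, and let $\Omega\subset\overline K$ be the
algebraic closure of $K_\alpha$.

\begin{Lem}\label{L:chart}
There are a graded subfield $F\subset\overline\KK$ with $F_0=\Omega$ and
$\deg_\alpha F=0$, a nonzero $\delta\in F$, and elements $x,y$ with
$\deg_\alpha x=\deg_\alpha y=1$, algebraically independent over $F$, with
the following properties.
\begin{enumerate}
\item The graded field $\KK'$ generated by $F,x,y$ contains $\KK$.
\item The extensions to $\KK'$ of the elements of $\D(\alpha)$ are exactly
the valuations $\ord_p$, where $p$ is a homogeneous prime of $F[x,y]$.
\item Put $\xi_x:=\delta x^{-1}\partial_y$. Then
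$\theta_\alpha=\delta/xy$ in type {\rm(T)} and $\theta_\alpha=\xi_x|_K$ in
type {\rm(F)}.
\end{enumerate}
In type {\rm(F)} we may assume that the automorphisms of $\overline\KK$
over $\KK$ preserve $F$ and act on $(x,y)$ by matrices in
$\SL_2(\Omega)$, with $\delta=1$.
\end{Lem}
\begin{proof}
In type (T) let $F$ be the sum of the $\overline\KK_\lambda$ with
$v^\pm(\lambda)=0$, choose $x,y$ with weights dual to $v^+,v^-$, and put
$\delta=\theta_\alpha xy$. The only homogeneous primes are $x,y$.

In type (F), by condition (2) of Definition \ref{def:pencil}, there is a
unique subfield $\Omega(t)\subset\overline K$ that is Galois over
$K\Omega$ with ramification indices $e_c$. Its Galois group is $\Gamma$.
Put $x=(\theta_\alpha t)^{-1/2}$, $y=tx$. Another choice of $t$ or of the
square root changes $(x,y)$ by an element of $\SL_2(\Omega)$. For
$a\in\KK_\lambda$ let $p_a$ be a product of powers of linear forms in
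$x,y$ having order $v_c(a)$ at each point over $c$. By condition (3) its
degree is $\deg_\alpha a$. By condition (1), $a/p_a\in\Omega$ if $a\in K$
or $a\in\theta_\alpha(K)$. If $a/p_a$ has weight zero, then $a^2$ is a
product of powers of such elements, so again $a/p_a\in\Omega$. Hence the
$a/p_a$ span over $\Omega$ a graded field $F$ with $F_0=\Omega$. The
remaining claims follow, since $\xi_x t=x^{-2}=\theta_\alpha t$.
\end{proof}

We call $(F,x,y)$ a {\it chart}, and the elements of $F[x,y]$
{\it polynomials}. Thus
\begin{equation}\label{eq:deg}
\text{if }v(a)\geqslant0\text{ for all }v\in\D(\alpha)\text{ and }
\deg_\alpha a<0,\text{ then }a=0.
\end{equation}
The valuations $\ord_p$ are $\Z$-valued. So, by Lemma \ref{L:ext}, a
derivation regular at $v\in\D(\alpha)$ is regular at the $\ord_p$ over $v$.

A {\it representative} of $\theta_\alpha$ is a derivation of the form
$\xi_x+a\alpha^\vee$. An example is
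$\xi_y:=-\delta y^{-1}\partial_x=\xi_x-(\delta/xy)\alpha^\vee$. If
$\deg_\alpha h\ne0$, there is a unique representative $\xi^h$ killing
$h$, and $v(\xi^h)\geqslant v(\xi)$ for any other representative $\xi$.
As $\xi_x$ kills $x$ and $F$, we get
$v(\xi^h)=v(\xi_x)=v(\theta_\alpha)$.

\begin{Lem}\label{L:monomial}
Any extension to $\KK'$ of a valuation of $\KK$ is monomial in a suitable
chart: its value on a Laurent polynomial in $x,y$ is the minimum of its
values on the terms.
\end{Lem}
\begin{proof}
In type (T) all homogeneous elements are monomials. In type (F) consider
the valuation on $\Omega(t)$. Either it is trivial on $\Omega$, or, being
divisorial on $K$, it is residually transcendental over $\Omega$. Since
$\Omega$ is algebraically closed, in both cases it is monomial in a
suitable coordinate $t$.
\end{proof}

\subsection{The local structure theorem and deformations}\label{SS:def}
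Fix $\KK$ and a set $\Pi^p$ orthogonal to $\X$, and assume that $\X$
contains a generic dominant weight. Then $L$ acts on $\KK$ by characters
and $P$ acts on $A:=\kk[N]\otimes\KK$. By an {\it action} we mean a Lie
algebra homomorphism $\g\to\Der A$ extending the action of $\p$.

Let $X$ be a $G$-variety with invariants $\KK,\Pi^p$. The local structure
theorem (\cite{Knop2}, Theorem 2.3, Proposition 2.4) provides an open
subset $P\times^LZ\subset X$ such that $(L,L)$ acts trivially on $Z$. So
$A$ is the algebra of $B$-finite elements of $\kk(X)$. It is $\g$-stable
and its fraction field is $\kk(X)$. Hence $X$ defines an action. This
action determines the birational class of $X$, because a
$\g$-equivariant birational map is $G$-equivariant.

There is a distinguished action $\pi_0$. It is $K$-linear and identifies
$\kk[N]\otimes\KK_\lambda$ with the sections of a homogeneous line bundle
on the big cell of the flag variety over $K$. The relative cochains
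$C^i:=\Hom_P(\bigwedge^i(\g/\p),\Der A)$ for $\pi_0$ form a differential
graded Lie algebra, and $\pi_0+\varphi$, $\varphi\in C^1$, is an action iff
\begin{equation}\label{eq:MC}
d\varphi+\tfrac12[\varphi,\varphi]=0.
\end{equation}
Restricting to $\n^-$ and evaluating at $1\in N$, we get
$$C^i=\bigoplus_{\gamma\in\N\Pi\cap\X}C^i_\gamma,\qquad
C^i_\gamma=\Hom_L\bigl({\textstyle\bigwedge^i}\n^-,\
\Der_{-\gamma}\oplus(\KK_{-\gamma}\otimes\n)\bigr).$$
The sum is finite and the bracket adds weights. The differential is that
of the Lie algebra $\n^-$. Here $\n^-$ acts trivially on
$\Der_{-\gamma}$, and it acts on $\af\oplus\n=\g/(\s+\n^-)$ by the adjoint
action, $\s\subset\lf$ being the annihilator of $\X$. In weight $\gamma$
the differential involves only coroots from $\af_\gamma$. So any
decomposition $\Der_{-\gamma}=\KK_{-\gamma}\af_\gamma\oplus E$ gives a
decomposition of complexes
\begin{equation}\label{eq:split}
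C_\gamma=(\KK_{-\gamma}\otimes B_\gamma)\oplus
\Hom_L({\textstyle\bigwedge^\bullet}\n^-,E).
\end{equation}
Here $B_\gamma$ is a finite dimensional complex over $\kk$, with
coefficients $\af_\gamma\oplus\n$, and the second summand has trivial
coefficients. We write $H^i_\gamma:=H^i(C_\gamma)$. Passing from $\KK$ to
a chart extends the scalars in $C_\gamma$ and $H^i_\gamma$.

Let $I$ be a set of nonzero elements of a submonoid of $\N\Pi\cap\X$,
closed under taking nonzero summands in this monoid. A {\it solution on
$I$} is a sum $\sum_{\gamma\in I}\varphi_\gamma$ satisfying (\ref{eq:MC})
in the weights from $I$. Two solutions are {\it equivalent} if they are
conjugate under the group $\exp\bigoplus_{\gamma\in I}C^0_\gamma$.
Suppose that all proper summands of $\gamma\notin I$ are in $I$. Then a
solution extends to $I\cup\{\gamma\}$ iff the {\it obstruction}
$o_\gamma\in H^2_\gamma$, the class of $[\varphi,\varphi]_\gamma$,
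vanishes. In that case the classes of extensions form a torsor under
$H^1_\gamma$, as the group acts freely by the next lemma.

A cochain is {\it regular} (resp. {\it logarithmic}) at $v$ if its
components in $\Der_{-\gamma}$ are so, and its components in
$\KK_{-\gamma}\otimes\n$ have $v\geqslant0$. These are the cochains whose
values preserve $\kk[N]\otimes\KK_{v\geqslant0}$ (resp. all
$\kk[N]\otimes\KK_{v\geqslant j}$), so they form a differential graded Lie
subalgebra. For $f\in\KK$ of generic weight, call $\varphi$
{\it $f$-normal} if $\varphi(\g)f=0$.

\begin{Lem}\label{L:normal}
A solution is carried to an $f$-normal one by a unique element of the
group. If the solution is logarithmic at $v$, or is regular at $v$ and
$v(f)=0$, then the same holds for its normal form.
\end{Lem}
\begin{proof}
Let $\lambda$ be the weight of $f$. For
$u\in C^0_\gamma=(\KK_{-\gamma}\otimes\n)^L$ and $u'\in\n^-$ we have
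$(du)(u')f=\pm\lambda([u',u])f$ at $1\in N$. This pairing of $\n^-$ and
$\n$ is nondegenerate. Hence $C^1_\gamma$ is the direct sum of
$dC^0_\gamma\cong C^0_\gamma$ and the space of normal cochains, and the
projection to $C^0_\gamma$ respects the conditions at $v$. Now use
induction on the height of $\gamma$.
\end{proof}

From now on a solution is called regular or logarithmic at $v$ if it is
equivalent to one with this property.

\begin{Lem}\label{L:val}
Let $\varphi$ be the $f$-normal solution defined by a $G$-variety $X$.
\begin{enumerate}
\item If $v$ is the valuation of a color and $v(f)=0$, then $\varphi$ is
regular at $v$.
\item If $v$ comes from a $G$-invariant valuation, then $\varphi$ is
logarithmic at $v$. The converse holds if $\kk(X)$ is generated by
$G$-finite functions.
\end{enumerate}
\end{Lem}
\begin{proof}
The functions $uf/f$, $u\in\g$, are the same as for $\pi_0$. They
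generate $\kk[N]$, because $N$ acts simply transitively on
$\lambda+\p^\perp\subset\g^*$. In (1) they lie in the local ring
$\mathcal O$ of the color. So $A\cap\mathcal O$ is a $B$-stable
$\kk[N]$-module and equals $\kk[N]\otimes\KK_{v\geqslant0}$. It is also
$\g$-stable. The same argument applies to the filtration defined by an
invariant valuation. Conversely, if $\varphi$ is logarithmic at $v$, the
spaces $\kk[N]\otimes\KK_{v\geqslant j}$ define a valuation of $\kk(X)$. It
induces a $\g$-stable, hence $G$-stable, filtration on every finite
dimensional $G$-submodule.
\end{proof}

Now let $\alpha\in\Pi\setminus\Pi^p$. The invariants in $A$ of the
unipotent radical of $P_\alpha$ form an algebra $\KK[z]$, on which
\begin{equation}\label{eq:sl2}
e_\alpha=\partial_z,\qquad e_{-\alpha}z=-z^2+s,\qquad
e_{-\alpha}a=(\deg_\alpha a)za+\xi(a)\quad(a\in\KK).
\end{equation}
Here $\xi\in\Der_{-\alpha}$ and $s\in\KK_{-2\alpha}$ are the components
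$\varphi_\alpha,\varphi_{2\alpha}$. No other multiple of $\alpha$ occurs
in $C^1$, and none occurs in $C^2$. The class of $\xi$ in
$H^1_\alpha=\Der_{-\alpha}/\KK_{-\alpha}\alpha^\vee$ is an invariant.

The {\it standard solution} of an $\alpha$-pencil is $(\xi,s)=(\xi_x,0)$.
For it, $\KK'[z]$ is a localization of the coordinate ring
$F[x,y,x',y']/(xy'-x'y-\delta)$ of $\SL_2$ over $F$, with
$x'=e_{-\alpha}x$, $y'=e_{-\alpha}y$, $z=x'/x$. So its class does not
change under a linear change of $x,y$. Therefore its normal form is
defined over $\KK$: in type (F) it is Galois invariant, and in type (T)
already $\xi_x=\theta_\alpha v^-$. The standard solution is logarithmic
at $v$ if $v(\theta_\alpha)\geqslant0$. It is regular at each
$v\in\D(\alpha)$, since $x$ may be chosen to be a unit there.

It also determines $\D(\alpha)$. Indeed, the elements of $\KK$ killed by
a power of $e_{-\alpha}$ are the polynomials, and $\D(\alpha)$ is the set
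of homogeneous essential valuations of $\KK\cap F[x,y]$.

\begin{Lem}\label{L:rankone}
For a $G$-variety $X$ and $\alpha\notin\Pi^p$ one of the following holds.
\begin{itemize}
\item[(a)] The color moved by $\alpha$ has valuation $\alpha^\vee$, and
$(\xi,s)$ is equivalent to $(0,0)$.
\item[(b)] The one or two colors moved by $\alpha$ have valuation
$\frac12\alpha^\vee$, and the class of $\xi$ is zero.
\item[(c)] The colors moved by $\alpha$ have distinct valuations. These
form a pencil whose standard solution is equivalent to $(\xi,s)$, and the
class of $\xi$ is nonzero.
\end{itemize}
\end{Lem}
\begin{proof}
This does not use the assumption on generic weights. Over the algebraic
closure of $\kk(X)^{P_\alpha}$ the generic $P_\alpha$-orbit is
$P_\alpha/H$. Let $\overline H$ be the image of $H$ in $\PGL_2$. The colors
moved by $\alpha$ correspond, up to Galois conjugacy, to the finite
$\overline H$-orbits in $B\backslash P_\alpha=\mathbb P^1$. Pull $\KK[z]$
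back to the product of $\SL_2$ and the connected center of a Levi
subgroup of $P_\alpha$. The elements of $\KK$ become characters of this
center times homogeneous rational functions of two matrix entries $x,y$,
and the valuations of the colors become the $\ord_p$.

If $\overline H$ contains a nontrivial unipotent element, only powers of
$x$ occur and we get (a). If $\overline H^\circ$ is a one-dimensional
torus, only monomials occur. We get (b) if $\ord_x=\ord_y$ on $\KK$,
which is always so for disconnected $\overline H$, and a pencil of type
(T) otherwise. If $\overline H$ is finite, then $K$ is the function field
of a form of $\mathbb P^1/\overline H$ over $K_\alpha=\kk(X)^{P_\alpha}$.
With $\theta_\alpha=e_{-\alpha}|_K$ we get a pencil of type (F), as
$e_{-\alpha}(y/x)=x^{-2}$.
\end{proof}

\begin{Lem}\label{L:finite}
Consider an action such that, for each $\alpha\notin\Pi^p$, either
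$\xi=s=0$, or $\xi=0$ and $\alpha^\vee$ is even on $\X$, or $(\xi,s)$ is
equivalent to the standard solution of a pencil. If $a\in\KK$ has
dominant weight and is nonnegative at all valuations of these pencils,
then $a$ generates a finite dimensional $\g$-module.
\end{Lem}
\begin{proof}
Since $a$ is a highest weight vector, it suffices to show that each
$e_{-\alpha}$ acts on it nilpotently. Only the second case with $s\ne0$
needs an argument. There $a$ is the product of a nonnegative power of
$s^{-1/2}$ and an element with $\deg_\alpha=0$, which is killed by
$e_{-\alpha}$. By (\ref{eq:sl2}), $e_{-\alpha}^3s^{-1/2}=0$.
\end{proof}

\subsection{Cohomology}\label{SS:coh}
We keep the assumptions of the previous subsection. Recall Kostant's
theorem, \cite{Kostant}. For a simple $\g$-module with lowest weight
$-\lambda$, the $L$-module $H^i(\n^-,\cdot)$ is multiplicity free with
lowest weights $\rho-w(\rho+\lambda)$, where $w$ runs over the minimal
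coset representatives of length $i$.

In particular, the second summand of (\ref{eq:split}) has no
$1$-cocycles unless $\gamma\in\Pi$. So for $\gamma\notin\Pi$ we have
$H^1_\gamma=\KK_{-\gamma}\otimes H^1(B_\gamma)$, and a cocycle and its
class are determined by its component in $\KK_{-\gamma}\otimes\n$. The
second summand has no $H^2$ unless $\gamma$ is a {\it Serre weight}, that
is, $\gamma=\beta+(1-\langle\alpha^\vee,\beta\rangle)\alpha$ with
$\alpha\ne\beta$ in $\Pi$.

\begin{Lem}\label{L:H1}
Let $\gamma\notin\Pi$ and $H^1(B_\gamma)\ne0$. Then
$\dim H^1(B_\gamma)=1$ and $\gamma$ is a spherical root compatible with
$\Pi^p$. If $\gamma=\alpha+\beta$ is in row $3$, then
$\alpha^\vee=\beta^\vee$ on $\X$.
\end{Lem}
\begin{proof}
This is clear for multiples of simple roots, so exclude them. We may
assume $K=\kk$. Let $\X^+$ be the monoid of dominant weights in $\X$. It
is saturated and generates $\X$, and $\Pi^p$ is the set of simple roots
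orthogonal to it. By \cite{ACF}, Theorem 3.1, the tangent space of the
Alexeev--Brion moduli scheme of $\X^+$ at its horospherical point is
multiplicity free, and its weights are, up to sign, spherical roots
compatible with $\Pi^p$.

A cocycle $\varphi$ of weight $\gamma$ gives the action
$\pi_0+\epsilon\varphi$ on $A[\epsilon]$, $\epsilon^2=0$. By the proof of
Lemma \ref{L:finite}, the highest weight vectors of its locally finite
part form $\kk[\X^+][\epsilon]$. So this part is a tangent vector to the
moduli scheme. Inverting the highest weight vectors recovers
$A[\epsilon]$. Thus $H^1(B_\gamma)$ embeds into the weight space
corresponding to $\gamma$.

In row 3 a cochain is given by $e_{-\alpha}\mapsto pe_\beta$,
$e_{-\beta}\mapsto qe_\alpha$, and its differential is
$\pm q\alpha^\vee\pm p\beta^\vee$. So the two coroots are proportional on
$\X$, and both equal $2$ on $\gamma$.
\end{proof}

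The next argument follows the computation of Leger and Luks, \cite{LL}.

\begin{Lem}\label{L:H2}
Let $H^2_\gamma\ne0$. Then there are a set $J$ of at most three simple
roots and at most three positive roots supported on $J$, one of them
simple, whose sum has at each node of $\gamma$ a coefficient not smaller
than that of $\gamma$. In particular, $\gamma$ has at most three nodes.
If it has three, then its coefficient at one of them is $1$.
\end{Lem}
\begin{proof}
If $w$ has length $i$, then $\rho-w\rho$ is a sum of $i$ positive roots,
one of them simple, supported on the letters of $w$. If the letters are
distinct, the last one has coefficient $1$. This settles the second
summand of (\ref{eq:split}). For the first one use the exact sequence
$$H^2(\n^-,\g)\to H^2(\n^-,\g/(\s+\n^-))\to H^3(\n^-,\s+\n^-),$$
and note that all weights of a simple $L$-module have the same
coefficients outside $\Pi^p$. The last term is a subquotient of
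$H^3(\n^-,\kk)\otimes(\s+\n^-)$, so these coefficients are bounded by those
of $\rho-w\rho$ with $w$ of length $3$. The lowest weights of the first
term are $\rho-w\rho-w\lambda$, where $w$ has length $2$ and $\lambda$ is
zero or a highest root. If $-w\lambda$ is positive, it is one of the two
roots with sum $\rho-w\rho$.
\end{proof}

\subsection{Spherical roots}\label{SS:roots}
\begin{Prop}[\cite{Luna}, \cite{BP}]\label{P:BP}
Consider a Luna system with $K=\kk$ and $\Sigma$ linearly independent.
There is a spherical homogeneous space with weight lattice $\X$, with the
given $\Pi^p$, and with valuation cone $\{v\mid v(\Sigma)\leqslant0\}$,
such that a simple root $\alpha$ moves two colors with distinct
valuations iff $\alpha\in\Sigma$. These valuations form $\D(\alpha)$.
\end{Prop}

This is the existence theorem for homogeneous spherical data, see also
\cite{Tim}, Section 30. To get such a datum, replace each $\sigma$ by
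the primitive element of $\X$ on its ray. When this turns $2\alpha$ into
$\alpha$, attach to $\alpha$ two colors with valuation
$\frac12\alpha^\vee$.

In the rest of the subsection the Luna system is arbitrary.

\begin{Lem}\label{L:indep}
Distinct elements of $\Sigma$ have nonpositive scalar product. So
$\Sigma$ is linearly independent, and $\gamma\in\N\Sigma$ has at least
$\#\Sigma_\gamma$ nodes. If $\gamma\in\N\Sigma\setminus\Sigma$ is a
spherical root compatible with $\Pi^p$, then $\gamma=\alpha+\beta$ with
$\alpha,\beta\in\Sigma\cap\Pi$, possibly equal.
\end{Lem}
\begin{proof}
For $\alpha\in\Sigma\cap\Pi$ and $\tau\in\Sigma\setminus\Pi$ apply (A) and
(\ref{eq:deg}) to $\theta_\tau$. For two nonsimple elements apply
Proposition \ref{P:BP} to the pair, and recall that the valuation cone is
a Weyl chamber, \cite{Brion}. The claim on nodes holds because the span
of $\Sigma$ meets the span of $\Pi^p$ trivially.

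For the last claim we may assume $\#\Sigma_\gamma=2$. Then $\gamma$ has
two nodes, with coefficients $(1,1)$, or $(1,2)$ in row 8. A nonsimple
spherical root with a single node has coefficient at least $2$ there. So
in the first case both summands are simple. In row 8 one summand is
simple. It is not $\alpha_2$, which is joined to $\Pi^p$, and
$\gamma-\alpha_1$ is not a multiple of an entry of the table.
\end{proof}

Let $\alpha\in\Sigma\cap\Pi$ and $\tau\in\Sigma\setminus\Pi$, and put
$d=d(\alpha,\tau):=-\langle\alpha^\vee,\tau\rangle\geqslant0$. The root
$\alpha$ is not joined to $\Pi^p$. A connected Dynkin diagram has at most
one {\it singularity}, by which we mean a multiple bond or a branch
point. Going through the table with ($\Sigma$1), ($\Sigma$2), we find the
following possibilities.

If $\alpha\in\Supp\tau$, then $\tau$ is in row 5 with $n=2$ and
$\alpha=\alpha_2$, or in row 8 with $\alpha=\alpha_1$ (in both cases
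$d=0$), or in row 12 with $\alpha=\alpha_1$ and $d=1$.

If $\alpha\notin\Supp\tau$ and $d>0$, then $\alpha$ is joined to a node
$\beta$ of $\tau$, and one of the following holds.
\begin{itemize}
\item[(i)] $\beta$ is the only node, and $\Supp\tau\cup\{\alpha\}$ has a
singularity. Either $d=2$ and $\tau$ is in row 6, row 9, or row 2 with
$\beta$ short and joined to $\alpha$ by a double bond; or $d=3$, $\tau$ is
in row 7 and $\Supp\tau\cup\{\alpha\}$ has type $F_4$.
\item[(ii)] $\tau$ is in row 3 and $\alpha$ is joined to both nodes. The
three roots form $A_3$ with $d=2$, or $C_3$ with $d=3$.
\item[(iii)] $\tau$ has two nodes and is in row 4 with $d\leqslant2$, or in
row 5 or 8 with $d=1$.
\end{itemize}

\begin{Lem}\label{L:two}
Let $\tau\ne\tau'$ lie in $\Sigma\setminus\Pi$. If $\alpha+\tau+\tau'$ has
at most three nodes, then $d(\alpha,\tau)=0$ or $d(\alpha,\tau')=0$.
\end{Lem}
\begin{proof}
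Suppose both are positive. Row 12 is excluded by linear independence. If
$\tau$ is as in (ii), then $\tau'$ has exactly one of the nodes of $\tau$,
contradicting ($\Sigma$2). So both supports are connected. If they are
joined to $\alpha$ at different nodes, both are as in (i) and we get two
singularities.

So they are joined to $\alpha$ at the same node $\beta$. By linear
independence one of them, say $\tau$, is as in (iii), and then
$\Supp\tau'\subset\Supp\tau$. As $\tau$ is dominant on its support, Lemma
\ref{L:indep} shows that $\tau$ is orthogonal to $\Supp\tau'$. Hence
$\tau$ is in row 5 or 8, $\beta$ is short, and $\tau'$ is as in (i). Rows 2
and 9 would give a second singularity, row 6 has a long node, and row 7
leaves no room for the other node of $\tau$.
\end{proof}

\section{Proofs of Theorems \ref{Thm:1}, \ref{Thm:2}, \ref{Thm:3}}\label{S:proofs}
We first treat systems and varieties that have enough functions, which
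we call ample. In Subsection \ref{SS:ample} we define $\Sy_X$ for an
ample $X$ and show that it determines $X$. Existence is proved by
solving (\ref{eq:MC}) one weight at a time. Subsection \ref{SS:two} deals
with sums of two simple roots, Subsection \ref{SS:one} with weights
involving at most one simple element of $\Sigma$, and Subsection
\ref{SS:exist} with all other weights. In Subsection \ref{SS:end} the
general case is reduced to the ample one by passing to a torus bundle.

\subsection{Ample varieties}\label{SS:ample}
\begin{defi}
A Luna system is {\it ample} if
\begin{itemize}
\item[(a1)] no central valuation in $\A$ is a multiple of a coroot or a
linear combination of two simple coroots;
\item[(a2)] the elements $a$ of dominant weight with $v(a)\geqslant0$ for
all $v\in\A$ generate the graded field $\KK$, and one of them has generic
weight.
\end{itemize}
A $G$-variety is {\it ample} if the same holds for the union $\A$ of its
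pencils from Lemma \ref{L:rankone}.
\end{defi}

In the ample case, for each $v\in\A$ there is $f$ of generic weight with
$v(f)=0$. So, by Lemma \ref{L:normal}, regularity of a solution at $v$
can be checked on a normal form, one weight at a time. On an ample
variety the elements from (a2) have no poles along colors, so $\kk(X)$ is
generated by $G$-finite functions.

Let $X$ be ample and $\varphi$ its $f$-normal solution. Let $M$ be the
monoid generated by the $\gamma$ with $\varphi_\gamma\ne0$, and $\Sigma$ the
set of its indecomposable elements. For $\sigma\in\Sigma$ the cochain
$\varphi_\sigma$ is a normal cocycle, so its class is nonzero. A change of
$f$ is effected by a group element with weights in $M$, so it changes
neither $M$ nor these classes. The simple roots in $\Sigma$ are those in
case (c) of Lemma \ref{L:rankone}, and they carry pencils. For the other
$\sigma$, Lemma \ref{L:H1} identifies the class of $\varphi_\sigma$ with an
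element $\theta_\sigma\in\KK_{-\sigma}$, once a basis of $H^1(B_\sigma)$ is
chosen. These data form $\Sy_X$.

\begin{Prop}\label{P:nec}
$\Sy_X$ is a Luna system. Every ample Luna system with $K=\kk$ is of this
form.
\end{Prop}
\begin{proof}
Axioms (S), ($\Sigma$2) follow from Lemma \ref{L:H1}. If
$2\alpha\in\Sigma$, we are in case (b) of Lemma \ref{L:rankone}, so
$\alpha^\vee$ is even on $\X$. A spherical root $\tau\ne\alpha,2\alpha$ with
$\langle\alpha^\vee,\tau\rangle>0$ is the sum of $\alpha$ and another simple
root, as $\alpha$ is not joined to $\Pi^p$. It is excluded from $\Sigma$ by
parity or by ($\Sigma$2). This proves ($\Sigma$1).

Let $v\in\A$ be the valuation of a color $D$. By Lemma \ref{L:val},
$\varphi$ is regular at $v$, so $v(\theta_\sigma)\geqslant0$ for
$\sigma\notin\Pi$. If $\sigma\in\Sigma\cap\Pi$ does not move $D$, then
$e_{-\sigma}$ is tangent to $D$. By (\ref{eq:sl2}) the normalized
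representatives of $\theta_\sigma$ are then logarithmic at $v$. This
proves (A).

For the second claim take $X$ from Proposition \ref{P:BP}. It is ample.
By Lemma \ref{L:val}(2) its set of indecomposable weights spans the same
cone as the given $\Sigma$. Both sets are linearly independent and
contain the same simple roots, so they are equal.
\end{proof}

Until Subsection \ref{SS:end} we fix an ample Luna system. Applying the
second claim to $\kk[\X]$ and $\{\sigma\}$, we see that
$H^1(B_\sigma)\ne0$ for $\sigma\in\Sigma\setminus\Pi$. We fix bases of
these lines.

\begin{defi}\label{d:adapted}
A solution on $I\subset\N\Sigma$ is {\it adapted} if the following holds
for those of the weights mentioned that lie in $I$.
\begin{enumerate}
\item For $\sigma\in\Sigma\setminus\Pi$ the class of $\varphi_\sigma$ is
$\theta_\sigma$.
\item For $\alpha\in\Sigma\cap\Pi$ the restriction to $\{\alpha,2\alpha\}$ is
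equivalent to the standard solution.
\item For adjacent $\alpha,\beta\in\Sigma\cap\Pi$ the restriction to
$\{\alpha,\beta,\alpha+\beta\}$ is regular at all
$v\in\D(\alpha)\cup\D(\beta)$.
\end{enumerate}
\end{defi}

\begin{Prop}\label{P:unique}
Any two adapted solutions on $I$ are equivalent. Ample varieties with
isomorphic Luna systems are equivariantly birational.
\end{Prop}
\begin{proof}
Take a minimal weight $\gamma$ where the normal forms differ. The
difference is a nonzero class in $H^1_\gamma$. By (1), (2) and Lemmas
\ref{L:H1}, \ref{L:indep}, $\gamma=\alpha+\beta$ for distinct
$\alpha,\beta\in\Sigma\cap\Pi$. They are adjacent, since
$\alpha^\vee\ne\beta^\vee$ on $\X$. We may assume
$\langle\alpha^\vee,\beta\rangle=-1$. By (3) the class is an element of
$\KK_{-\gamma}$ that is nonnegative on $\D(\alpha)$. Its degree is $-1$,
contradicting (\ref{eq:deg}).

The solution of an ample $X$ is adapted to $\Sy_X$. As $\Sigma$ is linearly
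independent, the constant factors allowed in an isomorphism of systems
can be removed by the action of $\Hom(\X,\kk^\times)$.
\end{proof}

\subsection{Two simple roots}\label{SS:two}
For $v\in\A$ the word {\it integral} will mean regular, and for $v\in\V$
it will mean logarithmic. Let $\alpha\ne\beta$ lie in $\Sigma\cap\Pi$, and
fix a chart for $\alpha$. There is $c\in F$ with $\deg_\beta c\ne0$. In
type (F) this holds because $\alpha^\vee,\beta^\vee$ are independent on
$\X$, and in type (T) it holds by (a1).

\begin{Lem}\label{L:vector}
Suppose that, for each $v\in\D(\alpha)$, the derivation
$\eta\in\Der_{-\gamma}$ is congruent modulo
$\KK\alpha^\vee+\KK\beta^\vee$ to one that is regular at $v$. If
$\langle\alpha^\vee,\gamma\rangle\geqslant3$, then $\eta\equiv0$. If
$\langle\alpha^\vee,\gamma\rangle=2$, then $\eta\equiv u\xi_x$ with $u\in F$.
\end{Lem}
\begin{proof}
Subtracting multiples of $\beta^\vee$, we may assume that $\eta$ and the
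regular derivations kill $c$. Then they differ by multiples of
$\alpha^\vee$, which do not affect $\eta(a)$, $a\in F$, or
$x\eta(y)-y\eta(x)$. So these elements are polynomials, of degrees
$-\langle\alpha^\vee,\gamma\rangle$ and
$2-\langle\alpha^\vee,\gamma\rangle$. They determine $\eta$ modulo
$\alpha^\vee$.
\end{proof}

\begin{Prop}\label{P:orth}
If $\alpha,\beta$ are orthogonal, then $o_{\alpha+\beta}=0$.
\end{Prop}
\begin{proof}
The obstruction is the commutator $[\xi,\zeta]$ of representatives of
$\theta_\alpha,\theta_\beta$, taken modulo $\KK\alpha^\vee+\KK\beta^\vee$.

Let both pencils have type (T). Up to sign, $\xi=\theta_\alpha v$ and
$\zeta=\theta_\beta w$ with arbitrary $v\in\D(\alpha)$, $w\in\D(\beta)$, and
$[\xi,\zeta]=\theta_\alpha\theta_\beta(w(\alpha)v-v(\beta)w)$. If the
pencils meet, take $v=w$. Otherwise $v^\pm(\beta)\leqslant0$ by (A). The sum
of these two numbers is $0$, so $v(\beta)=0$, and likewise $w(\alpha)=0$.

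Now let $\alpha$ have type (F). By (A) the commutator has a regular
representative at each valuation of either pencil. Lemma \ref{L:vector},
applied to both roots, gives $[\xi,\zeta]\equiv u\xi\equiv u'\zeta$, where
$u,u'$ have weights $-\beta,-\alpha$ and $\xi(u)=\zeta(u')=0$. Suppose
$u\ne0$. Then the restriction of $[\xi,\zeta]$ to $K$ is nonzero, so $u,u'$
are nonzero elements of $\KK$. Choose the representatives with
$\xi(u')=\zeta(u)=0$. The derivations $\xi/u'$ and $\zeta/u$ kill $u,u'$,
preserve $K$ and coincide on $K$. Hence
$[\xi,\zeta]=uu'[\xi/u',\zeta/u]$ vanishes on $K$, a contradiction.
\end{proof}

\begin{Prop}\label{P:adj}
If $\alpha,\beta$ are adjacent, there is an adapted solution on
$\{\alpha,\beta,\alpha+\beta\}$ that is integral at all $v\in\A\cup\V$.
\end{Prop}
\begin{proof}
We may assume $\langle\alpha^\vee,\beta\rangle=-1$.

{\it Step 1.} A cochain of weight $\alpha+\beta$ sends
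$e_{-\alpha},e_{-\beta},e_{-\alpha-\beta}$ to $pe_\beta,qe_\alpha,\eta$.
Equation (\ref{eq:MC}) in this weight merely determines the derivation
$\eta$. So representatives $\xi,\zeta$ of $\theta_\alpha,\theta_\beta$ define
a solution with $p=q=0$. Denote its class by $S(\xi,\zeta)$. All classes
form a torsor under $H^1_{\alpha+\beta}\cong\KK_{-\alpha-\beta}$. Conjugating
by $\exp(\pm ae_\alpha\pm be_\beta)$ and collecting the terms of weight
$\alpha+\beta$ with values in $\n$, we get
\begin{equation}\label{eq:change}
S(\xi+a\alpha^\vee,\zeta+b\beta^\vee)-S(\xi,\zeta)
=k_1\xi(b)+k_2\zeta(a)+k_3ab
\end{equation}
with constants $k_i$.

For $v\in\A\cup\V$ choose representatives $\xi_v,\zeta_v$ over $\KK$ that
are integral at $v$. This is possible by (A). Then $S(\xi_v,\zeta_v)$ is
integral at $v$, and so is any class $S$ with
\begin{equation}\label{eq:goal}
v(S-S(\xi_v,\zeta_v))\geqslant0.
\end{equation}

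{\it Step 2.} Let $\zeta$ be the representative over $\KK'$ killing $c$. It
is regular at all $\ord_p$, so it preserves $F[x,y]$. By
(\ref{eq:change}), $S(\xi_y,\zeta)-S(\xi_x,\zeta)=-k_2\zeta(\delta/xy)$ is a
Laurent polynomial of degree $-1$. Each of its monomials has exactly one
negative exponent. So it is uniquely $g_x-g_y$ with $g_x\in F[x^{\pm1},y]$
and $g_y\in F[x,y^{\pm1}]$. Put
$$S:=S(\xi_x,\zeta)+g_x=S(\xi_y,\zeta)+g_y.$$
By (\ref{eq:change}), $S$ satisfies (\ref{eq:goal}) at every $\ord_p$. It
is the only such class over $\KK'$, because there are no nonzero
polynomials of degree $-1$. The normalized trace from $\KK'_0$ to $K$
preserves this property, by Lemma \ref{L:chart}(2). So $S$ is defined
over $\KK$. By uniqueness, $S$ does not change if we change $x,y$
linearly, or add to $\zeta$ a polynomial multiple of $\beta^\vee$.

{\it Step 3.} Let $v\in\A\cup\V$, $v\notin\D(\alpha)$. Then
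$r:=v(\theta_\alpha)$ is a nonnegative integer, and we may assume
$v(\xi_v)=r$. Put $e=1$ if $v\in\D(\beta)$ and $e=0$ otherwise. We may
assume $v(\zeta_v)\geqslant-e$. Extend $v$ to $\KK'$ and choose $x,y$ as in
Lemma \ref{L:monomial}. Each of $\xi_x,\xi_y$ has the form
$\xi_v+a\alpha^\vee$ with $v(a)\geqslant r$, and $\zeta=\zeta_v+b\beta^\vee$
with $v(b)\geqslant-e$. By (\ref{eq:change}), $S(\xi_x,\zeta)$ and
$S(\xi_y,\zeta)$ differ from $S(\xi_v,\zeta_v)$ by elements with
$v\geqslant r-e$. As $v$ is monomial, $v(g_x)\geqslant r-e$ too. This proves
(\ref{eq:goal}) unless $r=0$, $e=1$.

{\it Step 4.} Let $r=0$, $e=1$. Write $a\approx a'$ if $v(a-a')>-1$. It
suffices to show that $b\approx$ a polynomial. Indeed, we may then
change $\zeta$ so that $b\approx0$. By Lemma \ref{L:ext} all three terms of
(\ref{eq:change}) become $\approx0$. Step 3 gives
$S\approx S(\xi_v,\zeta_v)$, and this is (\ref{eq:goal}) because $v$ is
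$\Z$-valued on $\KK$.

By Lemma \ref{L:ext},
\begin{equation}\label{eq:b}
\zeta(h)/h\approx(\deg_\beta h)\,b\quad\text{whenever }v(h)=0.
\end{equation}
So we are done if some $h\in F$ has $v(h)=0$, $\deg_\beta h\ne0$. Otherwise
$v=\kappa\deg_\beta$ on $F$ for some $\kappa\ne0$. Put
$m=v(x)-\kappa\deg_\beta x$ and $n=v(y)-\kappa\deg_\beta y$. They are not
both zero, by (a1). If $n\ne0$, apply (\ref{eq:b}) to the product of a
power of $y$ and a suitable element of $F$. We get that $b\approx$ a
constant multiple of $\zeta(y)/y$ plus a polynomial. The same holds for
$m$ and $x$. If $mn\ne0$, comparing the two expressions proves the claim,
since $v$ is monomial.

So let $m=0$, $n\ne0$. The polar part of $\zeta(y)/y$ is an element
$u\in Fx^2/y$ of weight $-\beta$, with $v(u)\geqslant-1$. We have to exclude
$v(u)=-1$. In that case
$$-1=v(u)=-2\kappa-n,\qquad
0=r=v(\delta/xy)=-\kappa\langle\beta^\vee,\alpha\rangle-n,$$
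whence $n>0$. Therefore $v=\kappa\beta^\vee+nw$, where
$w=\ord_y|_\KK\in\D(\alpha)$. As $u\ne0$, we have
$w(\theta_\beta)=\ord_y(\zeta)<0$, so $w\in\D(\beta)$ by (A). Thus $v,w$ are
distinct elements of $\D(\beta)$. In type (F) their restrictions to $K$
cannot be proportional. In type (T) we have $v=\beta^\vee-w$, forcing
$n=-1$. Both cases are impossible.
\end{proof}

\subsection{At most one simple root}\label{SS:one}
\begin{Prop}\label{P:one}
If $\Sigma'\subset\Sigma$ contains at most one simple root, then there is
an adapted solution on $\N\Sigma'\setminus\{0\}$.
\end{Prop}
\begin{proof}
{\it Step 1.} We shall substitute into the solution of a spherical
variety. Let $Y$ be an ample spherical variety for $G$ or
$G\times\kk^\times$, with the given $\Pi^p$, spherical roots $\Sigma'$ and
coefficients $t_\sigma$. Let $\af_Y$ be its space $\af$. Its solution has
the form $\sum_\gamma t^\gamma\otimes c_\gamma$. Here $t^\gamma$ is the
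monomial in the $t_\sigma$ of weight $-\gamma$, and
$c_\gamma:\n^-\to\af_Y\oplus\n$ is linear.

Let $\KK'$ be $\KK$ or a chart. Suppose we are given
$s_\sigma\in\KK'_{-\sigma}$ and a linear map $j$ from $\af_Y$ to commuting
derivations of $\KK'$ of weight zero, compatible with the action of
$\mathfrak t$, such that $j(h)s_\sigma=-h(\sigma)s_\sigma$. Then
$\sum_\gamma s^\gamma\otimes jc_\gamma$ is a solution over $\KK'$, because
the differential and the bracket of such cochains involve only these
relations. For $\sigma\notin\Pi$ its class in weight $\sigma$ is a nonzero
constant multiple of $s_\sigma$. We absorb the constants into the
$t_\sigma$.

If $\Sigma'\cap\Pi=\varnothing$, take $Y$ with lattice $\X$ from Proposition
\ref{P:nec}, and let $j$ be the natural map. We get a solution for
arbitrary coefficients, in particular for the $\theta_\sigma$.

{\it Step 2.} Let $\Sigma'\cap\Pi=\{\alpha\}$, and pass to a chart for
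$\alpha$. Solutions on subsets of $\N\Sigma'$ satisfying (1), (2) of
Definition \ref{d:adapted} are unique over $\KK'$, as in Proposition
\ref{P:unique}. The vanishing of obstructions can be tested over $\KK'$.
So it is enough to find a solution over $\KK'$.

By (A) each $\theta_\tau$, $\tau\in\Sigma'\setminus\{\alpha\}$, is a
polynomial of degree $d(\alpha,\tau)$. Let $W$ be the $\Omega$-space of all
tuples $(s_\tau)$ of polynomials of weights $-\tau$. We show that a
solution exists for every point of $W$ in place of $(\theta_\tau)$.

First let all $s_\tau$ be nonzero monomials, and put $s_\alpha=\delta/xy$.
Choose a sublattice $\X_1\subset\X$ of finite index having $\Z\Sigma'$ as a
direct summand. Let $\varepsilon$ be the basic character of $\kk^\times$.
Choose an integral functional $v^+$ on $\X_1\oplus\Z\varepsilon$ such that
$v^+(\varepsilon)=1$ and $-v^+(\sigma)$ is the exponent of $x$ in $s_\sigma$.
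Put $v^-=\alpha^\vee-v^+$. This defines an ample Luna system for
$G\times\kk^\times$ with $K=\kk$. Take the corresponding $Y$ and apply Step
1 with $j(v^+)=x\partial_x$. The standard solution $t_\alpha v^-$ of $Y$
goes to $\xi_x$, as required. This completes the proof in type (T).

{\it Step 3.} In type (F) we construct the normal solution for all points
of $W$ at once, by induction on the height of $\gamma$. All derivations
involved are $\Omega$-linear. So $\varphi_\gamma$ and $o_\gamma$ are polynomial
maps on $W$, whose degree in $s_\tau$ is the multiplicity $m_\tau$ of $\tau$
in $\gamma$. By Step 2, $o_\gamma$ vanishes on every tuple that becomes
monomial after a linear change of $x,y$.

By Step 1 we may assume $\alpha\in\Sigma_\gamma$ and $H^2_\gamma\ne0$. By
Lemmas \ref{L:H2}, \ref{L:two}, at most one $\tau\in\Sigma_\gamma$ has
$d=d(\alpha,\tau)>0$. If $d\leqslant2$, every binary form of degree $d$ is a
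monomial in suitable coordinates, and $o_\gamma=0$. If $d=3$, then
$o_\gamma$ vanishes on the cubics with a multiple root. So it is divisible
by the discriminant, which has degree $4$. But $m_\tau\leqslant3$ by Lemma
\ref{L:H2}. Indeed, in case (ii) a root of $C_3$ has coefficient at most
$1$ at the long simple root. In case (i) a root of a proper subdiagram
of $F_4$ has coefficients at most $2$, so $3m_\tau\leqslant6$. Hence
$o_\gamma=0$.
\end{proof}

\subsection{Existence in the ample case}\label{SS:exist}
\begin{Lem}\label{L:integral}
Let $v\in\A\cup\V$, and let $o\in C^2_\gamma$ be a cocycle integral at $v$.
If $o$ is a coboundary, then it is the coboundary of an integral cochain.
If the class of $o$ lies in $\KK_{-\gamma}\otimes H^2(B_\gamma)$, then its
coordinates have $v\geqslant0$.
\end{Lem}
\begin{proof}
Choose $h_1,\dots,h_r\in\KK$ whose weights restrict to a basis of
$\af_\gamma^*$, with $v(h_i)=0$ if $v\in\A$. Let $E$ consist of the
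derivations killing all $h_i$. Then (\ref{eq:split}) also decomposes the
integral cochains. Each summand is a complex over $\kk$ tensored with a
vector space, and its integral part is obtained by passing to a
subspace. Both claims follow.

Such $h_i$ exist unless $v\in\A$ is central and lies in $\af_\gamma$. In
that case $\gamma$ is not a Serre weight, by (a1). If $v(\gamma)\leqslant0$,
all cochains of weight $\gamma$ are regular. If $v(\gamma)\geqslant2$, only
zero is. If $v(\gamma)=1$, the regular ones form the complex
$\Hom_L(\bigwedge^\bullet\n^-,\KK_{-\gamma}v)$, which has no $H^2$. The claims
hold in each case.
\end{proof}

\begin{Prop}\label{P:exist}
There is an adapted solution on $\N\Sigma\setminus\{0\}$, integral at all
$v\in\A\cup\V$.
\end{Prop}
\begin{proof}
We add the weights $\gamma$ in order of height. If $\gamma\in\Sigma$, or
$\gamma$ is the sum of two equal or adjacent roots from $\Sigma\cap\Pi$, the
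extension is provided by (A), by the standard solution, or by
Proposition \ref{P:adj}. For all other $\gamma$ we have $H^1_\gamma=0$. So an
extension is unique up to equivalence, and is integral by Lemma
\ref{L:integral}. It remains to prove $o_\gamma=0$.

We may assume $H^2_\gamma\ne0$, so that $\#\Sigma_\gamma\leqslant3$. By
Propositions \ref{P:one}, \ref{P:unique} we may assume that
$\Sigma_\gamma$ contains at least two simple roots.

{\it Step 1.} Suppose $o_\gamma\in\KK_{-\gamma}\otimes H^2(B_\gamma)$, which is
automatic unless $\gamma$ is a Serre weight, and suppose
$\langle\alpha^\vee,\gamma\rangle>0$ for some $\alpha\in\Sigma\cap\Pi$. Then
$o_\gamma=0$ by Lemma \ref{L:integral} and (\ref{eq:deg}).

Let $\gamma=\beta+(1-\langle\alpha^\vee,\beta\rangle)\alpha$ be a Serre
weight. Then $\Sigma_\gamma=\{\alpha,\beta\}$. The orthogonal case is
Proposition \ref{P:orth}. Otherwise
$\langle\alpha^\vee,\gamma\rangle\geqslant3$. The component of $o_\gamma$ in the
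second summand of (\ref{eq:split}) is a derivation modulo
$\KK\alpha^\vee+\KK\beta^\vee$, and it vanishes by Lemma \ref{L:vector}. So the
previous paragraph applies.

Since $\gamma$ has positive scalar product with itself, this settles all
$\gamma$ with $\Sigma_\gamma\subset\Pi$.

{\it Step 2.} We are left with $\gamma=n\alpha+n'\alpha'+m\tau$, where
$n,n',m\geqslant1$, $\tau\notin\Pi$, $\gamma$ has three nodes
$\alpha,\alpha',\beta$, and both $\alpha^\vee$ and $\alpha'^\vee$ are
nonpositive on $\gamma$. This last condition forces every connected
component of $\{\alpha,\alpha'\}$ to contain a root not orthogonal to
$\tau$. Row 12 is thereby excluded. Let $d=d(\alpha,\tau)>0$.

We claim that $d(\alpha',\tau)=0$. In case (i) a second neighbor of $\beta$
would create a second singularity or a vertex of valence four. In cases
(ii), (iii) the root $\alpha'$ is a node of $\tau$, so $\tau$ is in row 5 or
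8, with $d=1$ and $d(\alpha',\tau)=0$. Hence $\alpha'$ is joined to $\alpha$.
The bond is simple, as the diagram already has a singularity. So
$2n'\leqslant n$ and $2n\leqslant n'+md$, whence
$$n\geqslant2,\qquad md\geqslant3.$$

Now apply Lemma \ref{L:H2}. In rows 5, 8 no node would have coefficient
$1$. In row 7 there is no room for $\alpha'$. In rows 6, 9 the nodes form
$A_3$, and the coefficient $2m\geqslant4$ at $\beta$ exceeds the bound $3$. In
row 2 the nodes form $B_3$, and we get $n'=1$ and $2m\leqslant5$. So the only
remaining weight is $\gamma=\alpha'+2\alpha+4\beta$ in type $B_3$.

{\it Step 3.} For this weight $H^2(B_\gamma)=0$. Indeed, the three roots are
orthogonal to $\Pi^p$, so we may assume that $\g$ has type $B_3$ and
$P=B$. A class is a graded extension of $\n^-$ by $\g/\n^-$. It splits iff
homogeneous lifts of the three generators satisfy the Serre relations.
In the basis $\alpha',\alpha,\beta$ the five Serre weights are $(2,1,0)$,
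$(1,2,0)$, $(1,0,1)$, $(0,2,1)$, $(0,1,3)$. Only the last one differs from
$\gamma$ by a weight of $\g/\n^-$.

So it suffices to split the extension over the subalgebra generated by
$e_{-\alpha},e_{-\beta}$, which belongs to a Levi subalgebra of type $B_2$.
The relevant part of $\g/\n^-$, where $\alpha'$ has coefficient $1$, is the
five-dimensional module. In the standard coordinates for $B_2$ we have
$\rho=(\frac32,\frac12)$, $\gamma$ restricts to $(1,2)$, and the highest
weight is $\lambda=(1,0)$. As $|\rho-\gamma|\ne|\rho+\lambda|$, the cohomology
vanishes by Kostant's theorem.
\end{proof}

\begin{Prop}\label{P:ample}
Theorem \ref{Thm:1} holds for ample systems and ample varieties.
\end{Prop}
\begin{proof}
Consider the action on $A$ from Proposition \ref{P:exist}. Choose finitely
many generators of $\KK$ as in (a2), one of them, $f$, of generic weight.
By Lemma \ref{L:finite} they generate finite dimensional $\g$-modules,
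which are $G$-modules. These modules generate a $G$-algebra. Its fraction
field contains $\KK$ and the functions $uf/f$, so it is the fraction field
of $A$. Let $X$ be the normalization of the spectrum of this algebra.
Then $\KK_X=\KK$. Since $X$ is affine, a simple root moves no color iff it
is orthogonal to $\X$, that is, lies in $\Pi^p$. The action defined by $X$
is the one we started with, and a standard solution determines its
pencil. So $\Sy_X$ is the given system.

Uniqueness is Proposition \ref{P:unique}. The claim on valuations follows
from Lemma \ref{L:val}(2), because the solution is logarithmic at $v$
exactly when $v\in\V$.
\end{proof}

\subsection{Completing the proofs}\label{SS:end}
\begin{proof}[Proof of Theorem \ref{Thm:1}]
By the local structure theorem, a central subgroup of $G$ acts trivially
on $X$ iff it acts trivially on $\KK_X$. So we may assume that $G$ is the
product of a torus and a simply connected group. Let $\omega_\alpha$ denote
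the fundamental weights.

{\it Step 1.} Given a Luna system, adjoin to $\KK$ an invertible variable
$t$ of weight $(\omega,1)\in\X(T\times\kk^\times)$, and prescribe integers
$v(t)$, $v\in\A$, almost all zero. Assume that the degree formulas of the
pencils and the conditions on $\X$ in (S), ($\Sigma$1), ($\Sigma$2) remain
true. As $K$ and the coefficients are unchanged, we get a Luna system for
$G\times\kk^\times$. The result of several such steps is called an
{\it extension}.

Every system has an ample extension. For $v\in\A$ let $t_v$ have value $1$
at $v$ and $0$ on the rest of $\A$. Give it the weight
$\sum_{\alpha}n_\alpha\omega_\alpha$, where $n_\alpha$ is the coefficient of $v$
in the degree formula of $\D(\alpha)$ (so $n_\alpha=0$ if
$v\notin\D(\alpha)$). Adjoin $t_v$ for all central $v$, for one $v$ from each
pencil, and for all $v$ that are nonzero on a fixed finite set of
generators of $\KK$. Adjoin also a variable of weight
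$2\sum_{\beta\notin\Sigma\cup\Pi^p}\omega_\beta$ on which $\A$ vanishes. Then
(a2) holds.

To check (a1), view the pencils of type (T) as the edges of a graph whose
vertices are the central elements of $\A$. Suppose that a vertex $v$ equals
$\sum c_\alpha\alpha^\vee$. Evaluating on the $t_w$, we see that the sum of the
$c_\alpha$ over the edges at $w$ is $1$ for $w=v$ and $0$ otherwise. Take an
edge at $v$ with $c_\alpha\ne0$ and look at its other end. There must be an
edge with a coefficient of the opposite sign, so $v$ is not a multiple of
a coroot. If only two coefficients are nonzero, they are opposite. Then
the sum over all vertices is $0$ instead of $1$.

{\it Step 2.} A {\it cover} of $X$ is a $G$-equivariant principal bundle
$\widetilde X$ under a torus $C$, over a $G$-stable open subset of $X$, such
that the same simple roots carry pencils for $X$ and for the
$G\times C$-variety $\widetilde X$. The colors of $\widetilde X$ are the
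preimages of those of $X$. So the last condition only says that the two
colors in case (b) of Lemma \ref{L:rankone} keep equal valuations.

Every $X$ has an ample cover. We may assume $X$ smooth, so that every
divisor defines a $G$-linearizable line bundle. Take the bundles of the
colors in $\A$ chosen as in Step 1, and the bundle of the sum of all
remaining colors. Their canonical sections give (a2). A central color $v$
of an $\alpha$-pencil is not moved by a root $\beta$ in case (a) or (b),
because $v(\alpha)=1$ while $\langle\beta^\vee,\alpha\rangle\leqslant0$. It is
moved by a root carrying a pencil iff $v$ belongs to that pencil, by the
proof of (A). So (a1) follows as in Step 1.

Define $\Sy_X$ as the part of $\Sy_{\widetilde X}$ of $C$-weight zero. It is a
Luna system. By (A), distinct elements of $\A$ remain distinct on
$\KK_X$, so $\Sy_{\widetilde X}$ is an extension of $\Sy_X$.

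The definition does not depend on the cover. The fiber product of two
ample covers is an ample cover of both, so it suffices to treat the case
when $X$ is already ample. For $f\in\KK_X$ the $f$-normal solution of $X$ is
the restriction of that of $\widetilde X$. The classes in the indecomposable
weights remain nonzero. For simple roots this is the definition of a
cover, and the other classes are read off from the components in $\n$.

{\it Step 3.} Given a system $\Sy$, realize an ample extension of it by a
$G\times C$-variety $\widetilde X$, using Proposition \ref{P:ample}. The torus
$C$ acts generically freely. So $\widetilde X$ is birationally a cover of a
$G$-variety $X$ with $\kk(X)=\kk(\widetilde X)^C$, and $\Sy_X=\Sy$.

Now let $\Sy_{X_1}=\Sy_{X_2}=\Sy$, and let $\widetilde X_i$ be ample covers with
tori $C_i$. Adjoining to $\Sy$ the variables of both extensions, we get an
ample system. Realize it by a $G\times C_1\times C_2$-variety $X^+$. By
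Proposition \ref{P:unique}, $X^+/C_2$ is equivariantly birational to
$\widetilde X_1$, and $X^+/C_1$ to $\widetilde X_2$. So both $X_i$ are
equivariantly birational to $X^+/(C_1\times C_2)$.

Finally, the invariant valuations of $\kk(X)$ are the restrictions of those
of $\kk(\widetilde X)$, see \cite{Tim}, Section 19. The numbers
$v(\theta_\sigma)$ depend only on $v|_{\KK_X}$. This proves the last
assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:2}]
By (\ref{eq:sl2}), the field $\kk(X)^{P_\alpha}$ equals $K_\alpha$ for
$\alpha\in\Sigma$, and equals $K$ for the other simple roots. So the
intersection in the theorem is $\kk(X)^G$. By Rosenlicht's theorem it is
$\kk$ iff $X$ has an open orbit. Equivariantly birational homogeneous spaces
are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:3}]
Put $\X=\Z\Pi$, $\Pi^p=\varnothing$, $\Sigma=\Pi$. For
$\lambda=\sum n_\alpha\alpha$ let $\KK_\lambda$ be the space of rational
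sections of the line bundle $\bigotimes\mathcal T_\alpha^{\otimes n_\alpha}$. Let
$\theta_\alpha$ be the differential along the fibers of
$Y_\alpha\to Z_\alpha$, and let $\D(\alpha)$ consist of the orders along the
prime divisors of $Y$ dominating $Z_\alpha$. By the assumption on degrees
this is a pencil of type (F) with trivial $\Gamma$.

Let $D$ be a prime divisor not dominating $Z_\beta$. A local generator of
$\mathcal T_\beta$ at $D$ is a regular vector field killing a function of
nonzero order along $D$. So it is tangent to $D$, and
$\ord_D(\theta_\beta)\geqslant0$. Thus (A) holds, and Theorem \ref{Thm:1}
provides $X$.
\end{proof}

\end{document}
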